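# Exponential ergodicity for equations driven by fractional and tempered fractional Lévy noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hairer proved that dissipative equations driven by additive fractional Brownian motion converge to equilibrium, with a bound no better than $t^{-1/8}$. Under the same hypotheses we prove that the convergence is exponential, for every Hurst index $H$. For multiplicative noise with $H>1/4$, elliptic or hypoelliptic and controllable, a Lyapunov condition gives the rate $\exp(-ct^{\min(1,2-2H)})$, and this exponent is optimal. We also prove exponential convergence for non-convex Langevin equations driven by a pure-jump tempered fractional Lévy process of the second kind.

## 1. Introduction

Boniece, Didier and Sabzikar [BDS] introduced the tempered fractional Lévy processes TFLP and TFLP II, with Langevin equations driven by them as an intended application. The basic question about an equation

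$$dX_t=b(X_t)\,dt+\sigma(X_t)\,d\Xi_t,\qquad X_t\in\mathbb R^n, \tag{1.1}$$

whose noise $\Xi$ has memory, is whether it has a unique equilibrium and how fast that equilibrium is reached. The two standard hypotheses on the drift are, for some $\kappa>0$,

$$\langle b(x)-b(y),x-y\rangle\le C-\kappa|x-y|^2, \tag{D}$$

and the weaker Lyapunov condition

$$\langle b(x),x\rangle\le C-\kappa|x|^2. \tag{L}$$

Both allow several wells.

### Previous results

For fractional Brownian motion (fBm) with $H\ne1/2$, the best results I know are the following.

* Hairer [H] treats additive non-degenerate noise under (D), a one-sided Lipschitz bound and polynomial growth, with $b$ globally Lipschitz if $H>1/2$. His total variation rate is $t^{-1/8+\varepsilon}$ for $H>1/4$ and $t^{-H(1-2H)+\varepsilon}$ otherwise.
* Fontbona and Panloup [FP] and Deya, Panloup and Tindel [DPT] obtain $t^{-1/8+\varepsilon}$ under (L), for uniformly elliptic multiplicative noise and $H>1/3$.
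* Hairer and Pillai [HP1, HP2] prove uniqueness of the equilibrium for hypoelliptic equations with $H>1/3$, without a rate.
* Faster rates require convexity or near-convexity. Panloup and Richard [PR] obtain $\exp(-ct^{2(1-H)/3-\varepsilon})$ for drifts with no repulsive region. Li and Sieber [LS] obtain an exponential rate when the repulsion is sufficiently small. After their Theorem 1.3 they ask whether there is a threshold beyond which the exponential rate fails.

For fractional Lévy noise, Fink and Klüppelberg [FK] construct stationary solutions of the linear equation and of its state-space transforms. I know of no convergence result for general non-convex drifts.

### Conventions

The noise is two-sided, has stationary increments and vanishes at time $0$. An initial condition $X_0$ is *admissible* if it is a measurable function of the past of the driving processes and of an independent random variable. These are the generalised initial conditions of [H], and all initial conditions below are admissible. A *stationary solution* is a solution from an admissible initial condition that is stationary as a process.

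We write $\|\mu-\mu'\|_{TV}=\sup_A|\mu(A)-\mu'(A)|$. The law of the whole future path after time $t$, on the product $\sigma$-field, is $\mathcal L(X_{t+\cdot})$. Positive constants $c,C$ may change from line to line.

### Results

Say that a centred continuous Gaussian process $G$ satisfies **(G)** if, up to an invertible matrix, its coordinates are i.i.d. with stationary increments and

$$\mathbb E|G^i_t|^2=\int_{\mathbb R}\frac{|e^{it\xi}-1|^2}{\xi^2}f(\xi)\,d\xi,\qquad f(\xi)\ge \frac{c\,\xi^2}{(1+\xi^2)^{\ell}}\quad\text{for some }\ell\in\mathbb N .$$

Up to constants, $f=|\xi|^{1-2H}$ for fBm. For tempered fBm of the first and second kinds, $f=\xi^2(\lambda^2+\xi^2)^{-d-1}$ and $f=(\lambda^2+\xi^2)^{-d}$. All three satisfy (G).

**Theorem 1 (additive noise).** *Let $b$ be globally Lipschitz and satisfy (D), and let $\sigma=I$. Let $\Xi=G+J$, where $G$ satisfies (G) and $J$ is an independent measurable process with stationary increments and $\mathbb E|J_t|$ locally bounded. Then (1.1) has a stationary solution $X^*$, unique in law, and*

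$$\|\mathcal L(X_{t+\cdot})-\mathcal L(X^*)\|_{TV}\le C(1+\mathbb E|X_0|)\,e^{-ct}.$$

Taking $J=0$ answers the question of Li and Sieber: there is no threshold. The theorem also covers fractional Lévy processes, TFLP and TFLP II whenever the driving Lévy process has a non-degenerate Brownian part.

Next let $\Xi=B$ be an $m$-dimensional fBm, in one of two settings.

* **(I)** $H\in(1/4,1)$, $\sigma\in C_b^\infty(\mathbb R^n;\mathbb R^{n\times m})$, and $b$ is locally Lipschitz, has linear growth and satisfies (L). The equation is understood in the Young or geometric rough path sense.
* **(II)** $H\in(0,1)$, $\sigma$ is constant, and $b$ is locally Lipschitz, has polynomial growth and satisfies (D).

A *control* is a path $u\in W^{1,1}$ with $u(0)=0$, used in place of $B$. We assume one of the following.

* **(C)** There is $T_0>0$ such that every $(x,y)\in\mathbb R^{2n}$ has a neighbourhood on which one can choose, continuously in $(x',y')$, a control steering $x'$ to $y'$ in time $T_0$.
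* **(C′)** We are in setting (I), $H>1/2$ and $b$ is smooth. For some $x_*$ and $t_0$, every point can be steered arbitrarily close to $x_*$ in time $t_0$, and the parabolic Hörmander condition holds at $x_*$.

Condition (C) holds if $\sigma$ has rank $n$ everywhere, since one can then follow straight lines. In setting (I) with smooth $b$, it also follows from Hörmander's condition and approximate controllability (§4.5). Condition (C′) holds under the hypotheses of the uniqueness theorem of [HP1].

**Theorem 2 (general coefficients).** *Assume (I) or (II), and (C) or (C′). Put $\beta=\min(1,2-2H)$. Then (1.1) has a stationary solution $X^*$, unique in law, and*

$$\|\mathcal L(X_{t+\cdot})-\mathcal L(X^*)\|_{TV}\le C(1+\mathbb E|X_0|)\,e^{-ct^\beta}.$$

Theorem 2 for $H<1/2$ and Theorem 1 for $H>1/2$ give an exponential rate under all the hypotheses of [H]. Under (L) alone, long memory does slow the convergence.

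**Theorem 3 (optimality).** *There is $b:\mathbb R\to\mathbb R$, satisfying (L) and with bounded derivatives of all orders, with the following property. For every $H>1/2$ and $x\ne y$, the solutions of $dX=b(X)dt+dB$ from $x$ and $y$ satisfy*

$$\|\mathcal L(X^x_t)-\mathcal L(X^y_t)\|_{TV}\ge\exp(-Ct^{2-2H}\log t)\quad\text{for all large }t.$$

Finally we treat the pure-jump model of [BDS]. Let $L$ have i.i.d. coordinates, each a centred square-integrable Lévy process with no Brownian part and with Lévy measure $\nu$. For $d>-1/2$ and $\lambda>0$, TFLP II is

$$\Xi_t=\int_{\mathbb R}\big(g(t-s)-g(-s)\big)\,dL_s,\qquad g(x)=\frac{\mathbf 1_{x>0}}{\Gamma(1+d)}\Big(x^de^{-\lambda x}+\lambda\int_0^xs^de^{-\lambda s}ds\Big).$$

We assume that, for some $\alpha\in(0,2)$,

$$s_\pm(\varepsilon):=\int_{0<\pm z\le\varepsilon}z^2\,\nu(dz)\ge c\,\varepsilon^{2-\alpha},\qquad 0<\varepsilon\le1. \tag{1.2}$$

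This holds for the tempered stable noise simulated in [BDS]. It does not require $\nu$ to have a density.

**Theorem 4 (pure-jump noise).** *Let $\Xi$ be a TFLP II satisfying (1.2), let $\sigma=I$, and let $b$ be globally Lipschitz and satisfy (L). Then (1.1) has a stationary solution $X^*$, unique in law. There is $c>0$ such that, for all $s_1,\dots,s_k\ge0$ and all bounded Lipschitz $F$,*

$$|\mathbb EF(X_{t+s_1},\dots,X_{t+s_k})-\mathbb EF(X^*_{s_1},\dots,X^*_{s_k})|\le C_{F,s}(1+\mathbb E|X_0|)\,e^{-ct}.$$

### Method and scope

The couplings of [H, FP, DPT] proceed forward in time, and each failed attempt leaves a memory that must be waited out. We instead write the Gaussian noise as $R+Z$, where $Z$ consists of i.i.d. smooth bumps on disjoint blocks and $R$ is independent of $Z$. Given the *entire* path of $R$, future included, the solution is a Markov chain. All the memory sits in $R$, which the two solutions share.

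The splitting is in the spirit of finite-range decompositions of Gaussian fields [BGM]. For Harris-type arguments in a random environment, see [LR]. Theorem 4 uses a different method.

Pure-jump noise that is untempered or of the first kind is not covered. For $H>1/2$ and non-Lipschitz $b$, only the stretched exponential bound is proved.

## 2. Four lemmas

Let $\mathcal H$ be the Cameron–Martin space of $G$. If $h(0)=0$ and $h'$ is bounded with compact support, then $h(t)=\frac1{2\pi}\int\frac{e^{it\xi}-1}{i\xi}\widehat{h'}(\xi)\,d\xi$. Applying Cauchy–Schwarz to linear combinations of values of $h$ gives

$$\|h\|_{\mathcal H}^2\le C\int|\widehat{h'}(\xi)|^2f(\xi)^{-1}d\xi. \tag{2.1}$$

Under (G), therefore, $\|h\|_{\mathcal H}\le C\|h\|_{W^{\ell,2}}$ for $h\in C_c^\infty(0,\infty)$.

For any centred Gaussian process, the Cameron–Martin formula and Cauchy–Schwarz give

$$\mathbb P(G\in A)\ge e^{-\|h\|_{\mathcal H}^2}\,\mathbb P(G+h\in A)^2. \tag{2.2}$$

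**Lemma 1 (splitting).** *Let $G$ satisfy (G), let $T>0$, and let $\varphi_1,\varphi_2,\ldots\in C_c^\infty(0,T)$ be vector-valued. If the numbers $\varepsilon_j>0$ are small enough, then on an extension of the probability space there are i.i.d. standard Gaussians $\zeta_{k,j}$ such that, with*

$$Z_t=\sum_{k\ge0}\sum_{j}\varepsilon_j\zeta_{k,j}\,\varphi_j(t-kT),$$

*the process $R=G-Z$ is Gaussian and independent of $(\zeta_{k,j})$.*

*Proof.* For finitely supported $a$, put $Qa=\sum a_{k,j}\varepsilon_j\varphi_j(\cdot-kT)$. Different blocks have disjoint supports, so

$$\|Qa\|^2_{\mathcal H}\le C\sum_k\Big\|\sum_ja_{k,j}\varepsilon_j\varphi_j\Big\|^2_{W^{\ell,2}}\le C\Big(\sum_j\varepsilon_j^2\|\varphi_j\|_{W^{\ell,2}}^2\Big)\|a\|_{\ell^2}^2 .$$

Choose the $\varepsilon_j$ so that $Q:\ell^2\to\mathcal H$ is a contraction and $\sum\varepsilon_j\|\varphi_j\|_{C^1}<\infty$.

Let $\mathcal I$ be the isonormal process on $\mathcal H$ with $\mathbb E[\mathcal I(h)G_t]=h(t)$, and let $\mathcal I'$ be an independent isonormal process on $\ell^2$. Then

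$$\zeta(a)=\mathcal I(Qa)+\mathcal I'\big((1-Q^*Q)^{1/2}a\big)$$

is isonormal on $\ell^2$. Its coordinates satisfy $\mathbb E[\zeta_{k,j}G_t]=\varepsilon_j\varphi_j(t-kT)=\mathbb E[\zeta_{k,j}Z_t]$. So $R$ and $\zeta$ are jointly Gaussian and uncorrelated. ∎

Since $R=G$ on $(-\infty,0]$, any two admissible initial conditions can be realised so that

$$\mathcal G=\sigma(R,J,X_0,X_0')\quad\text{is independent of }(\zeta_{k,j}). \tag{2.3}$$

**Lemma 2 (covering).** *Let $\mathfrak B\subset\mathbb R^n$ be a closed ball and $F:\mathfrak B\to\mathbb R^n$ be $\Lambda$-Lipschitz. Let $U$ be a ball such that $y+\theta-F(\theta)\in\mathfrak B$ for all $y\in U$ and $\theta\in\mathfrak B$. Then for every Borel set $A$,*

$$\mathrm{Leb}\{\theta\in\mathfrak B:F(\theta)\in A\}\ge\Lambda^{-n}\,\mathrm{Leb}(A\cap U).$$

*Proof.* By Brouwer's theorem, $\theta\mapsto y+\theta-F(\theta)$ has a fixed point, so $U\subset F(\mathfrak B)$. A $\Lambda$-Lipschitz map multiplies volume by at most $\Lambda^n$. ∎

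The next lemma is the argument of Hairer and Mattingly [HM].

**Lemma 3 (contraction).** *Let $\gamma,p_0\in(0,1)$, $M\ge1$ and $\bar M=4M/(1-\gamma)$. Let $P_1,\dots,P_N$ be Markov kernels on $\mathbb R^n$ such that*

$$\int|y|\,P_i(x,dy)\le\gamma|x|+M\ \text{ for all }x,\qquad\|P_i(x,\cdot)-P_i(x',\cdot)\|_{TV}\le1-p_0\ \text{ for }|x|,|x'|\le\bar M.$$

*Then, with $c=c(\gamma,M,p_0)>0$,*

$$\|\mu P_1\cdots P_N-\mu'P_1\cdots P_N\|_{TV}\le e^{-cN}\Big(1+\int|x|\,d(\mu+\mu')\Big).$$

*Proof.* Put $a=p_0/(4M)$, $s=|x|+|x'|$ and $\mathfrak d(x,x')=\mathbf 1_{x\ne x'}(1+as)$. Couple $P_i(x,\cdot)$ and $P_i(x',\cdot)$ maximally. The mean of $\mathfrak d$ is then at most $1-p_0/2+\gamma as$ if $s\le\bar M$, and at most $1+\frac{1+\gamma}2as$ if $s>\bar M$. In both cases it is at most $e^{-c}\mathfrak d(x,x')$. Iterate. ∎

**Lemma 4 (equilibrium).** *Suppose that $X_t$ is continuous in $X_0$ for fixed noise, and that the solution $X^0$ from $0$ satisfies $\sup_t\mathbb E|X^0_t|<\infty$. Suppose that, for any two integrable initial conditions, the bounded-Lipschitz distance between corresponding finite-dimensional laws of $X_{t+\cdot}$ and $X'_{t+\cdot}$ tends to $0$. Then there is an integrable stationary solution, and all stationary solutions have the same law.*

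*Proof.* Let $\xi_s$ be the value at time $0$ of the solution started from $0$ at time $-s$. These variables are measurable with respect to the past and bounded in $L^1$. So a subsequence $\xi_j$, $j\to\infty$, converges stably to an integrable admissible $X^*_0$.

By continuity, the solutions from $\xi_j$ converge to $X^*$ in finite-dimensional law. They are distributed as $X^0_{j+\cdot}$. The hypothesis, applied to $0$ and $\xi_s$, shows that $X^0_{j+\cdot}$ and $X^0_{j+s+\cdot}$ have the same limit. Hence $X^*$ is stationary.

If $X'$ is another stationary solution, compare $X_0^*$ with $X_0'\mathbf 1_{|X_0'|\le r}$. Let $t\to\infty$ and then $r\to\infty$. ∎

So for Theorems 1, 2 and 4 it suffices to bound the first moment and to compare two solutions.

## 3. Proof of Theorem 1

Let $K$ be the Lipschitz constant of $b$. By (D) and the Lipschitz bound, there is $D$ with

$$\langle b(x)-b(y),x-y\rangle\le(D-\kappa|x-y|)\,|x-y|. \tag{3.1}$$

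On $[k,k+1]$, the function $y_t=X_t-(\Xi_t-\Xi_k)$ satisfies $\frac d{dt}|y|\le C-\kappa|y|+K|\Xi_t-\Xi_k|$. Hence $\sup_t\mathbb E|X_t|\le C(1+\mathbb E|X_0|)$.

Choose $\delta\in(0,1/2)$ with

$$q_0:=e^{-\kappa(1-2\delta)}+2K\delta<1.$$

Choose a scalar $\varphi\in C_c^\infty(0,1)$ that equals $1$ on $[\delta,1-\delta]$ and is monotone on either side. Lemma 1 with $T=1$ gives $Z_t=\sum_{k\ge0}\theta_k\varphi(t-k)$, where the $\theta_k$ are i.i.d. $N(0,\varepsilon^2I_n)$.

Condition on $\mathcal G$ from (2.3). Let $\bar X$ be the solution from $X_0$ with noise $R+J$; it is now deterministic. Both $X-\bar X$ and $X'-\bar X$ solve

$$\dot\rho_t=b(\bar X_t+\rho_t)-b(\bar X_t)+\theta_k\varphi'(t-k),\qquad t\in[k,k+1].$$

At integer times they are therefore Markov chains with the same kernels $P_k$. By (3.1),

$$\tfrac d{dt}|\rho|\le D-\kappa|\rho|+|\theta_k|\,|\varphi'(t-k)|. \tag{3.2}$$

Thus $|\rho_{k+1}|\le e^{-\kappa}|\rho_k|+D+2|\theta_k|$. This is the first hypothesis of Lemma 3, with deterministic $\gamma$ and $M$.

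Suppose $|\rho_k|\le\bar M$, and put $a=\bar M+D/\kappa$. Write $F(\theta)=-\rho_{k+1}$ as a function of $\theta=\theta_k$. By Gronwall's lemma, $F$ is $2e^K$-Lipschitz. By (3.2),

$$\sup_{[k,k+1]}|\rho|\le a+2|\theta|,\qquad|\rho_{k+1-\delta}|\le a+e^{-\kappa(1-2\delta)}|\theta|.$$

On the last interval of length $\delta$, the bump contributes $-\theta$ and the drift contributes at most $K\delta\sup|\rho|$. Hence

$$|\theta-F(\theta)|\le2a+q_0|\theta|.$$

Lemma 2 applies with $U$ the unit ball and $\mathfrak B$ the centred ball of radius $(1+2a)/(1-q_0)$. The density of $\theta_k$ is bounded below on $\mathfrak B$. So $P_k(\rho,\cdot)\ge c\,\mathrm{Leb}|_U$ for $|\rho|\le\bar M$, and $c$ depends neither on $k$ nor on $\mathcal G$.

By Lemma 3, the conditional laws of $X_N$ and $X_N'$ are within $e^{-cN}(1+|X_0-X_0'|)$ in total variation. Given $\mathcal G$, each path after time $N$ is the same function of its position at time $N$ and of the independent variables $(\theta_k)_{k\ge N}$. So the same bound holds for the future paths. Take expectations and apply Lemma 4. ∎

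## 4. Proof of Theorem 2

We assume (C) until §4.5. The block length $T$ is an integer, chosen in §4.3.

### 4.1 Pathwise facts

Fix $q>\max(1,(H+\frac12)^{-1})$. In setting (I), also fix $p>1/H$. Take $p$ and $q$ close enough to these bounds that $q<p<4$ and $1/p+1/q>1$, which is possible because $H>1/4$.

Let $\mathcal W$ be the Polish space of geometric $p$-rough paths on $[0,T]$, and let $\|w\|_j$ be the homogeneous $p$-variation norm on $[j,j+1]$. In setting (II), let $\mathcal W$ be the continuous paths from $0$ with the uniform norm, and let $\|w\|_j$ be the oscillation on $[j,j+1]$.

Let $\mathcal V$ be the closure in $q$-variation of the smooth paths from $0$. Write $|h|_j$ for the $q$-variation on $[j,j+1]$.

We use the following standard facts [FV, Chapters 9, 11 and 15]. They are elementary in setting (II).

1. Translation $(w,h)\mapsto w\oplus h$ is a continuous action of $\mathcal V$ on $\mathcal W$, and $\|w\oplus h\|_j\le C(\|w\|_j+|h|_j)$.
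2. Define the lift of a path as the limit in $\mathcal W$ of its dyadic piecewise linear interpolations, when this exists. Adding $h\in\mathcal V$ to a path translates its lift by $h$. The lift of $B$ exists almost surely, $\|B\|_j$ has all moments, and $0$ belongs to the support of the law of the lift.
3. On an interval where $w$ has norm at most $\varepsilon\le 1$, the flow $\psi$ of $d\psi=\sigma(\psi)dw$ satisfies $|\psi(y)-y|+|D\psi(y)^{-1}-I|\le C\varepsilon$, and $D\psi$, $D^2\psi$ are bounded. Both $\psi$ and $D\psi$ depend continuously on $w$.

We identify paths with their lifts. Let $\Phi(x,w)$ be the solution at time $T$ from $x$ with noise $w$.

**Lemma 5.** *There are $\gamma\in(0,1)$, $\mu\ge2$ and $C$, independent of $T$, such that*

$$|X_{j+s}|\le\gamma^s|X_j|+C(1+\|w\|_j)^\mu,\qquad0\le s\le1.$$

*The map $\Phi$ is continuous. On any finite-dimensional space of smooth paths, $h\mapsto\Phi(x,w\oplus h)$ is Lipschitz on bounded sets, uniformly for bounded $(x,w)$.*

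*Proof.* In setting (I) we use the flow decomposition of [RS]. Cut $[j,j+1]$ into at most $1+(\|w\|_j/\varepsilon)^p$ intervals as in fact 3. On each of them $X=\psi(y)$, where $\dot y=D\psi(y)^{-1}b(\psi(y))$. For a small fixed $\varepsilon$, linear growth and (L) give

$$\langle\dot y,y\rangle\le\langle b(X),X\rangle+C\varepsilon(1+|y|)^2\le C-\tfrac\kappa2|y|^2.$$

So $|X_t|\le e^{-\kappa(t-s)/2}|X_s|+C$ on an interval starting at $s$. Concatenating the intervals gives the bound.

In setting (II), put $\tilde w=\sigma(w-w_j)$. Then $y=X-\tilde w$ satisfies $\langle\dot y,y\rangle\le C-\kappa|y|^2+|b(\tilde w)||y|$, and the bound follows from polynomial growth.

Translation by a smooth $h$ replaces $b$ by $b+\sigma\dot h$. The remaining claims follow from the bound just proved and Gronwall's lemma for $y$. ∎

In particular $\sup_t\mathbb E|X_t|\le C(1+\mathbb E|X_0|)$. The exponent $\beta$ comes from the next lemma.

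**Lemma 6.** *Every $h\in\mathcal H$ has increments in $\mathcal V$ on each block, and $\sum_{j=0}^{N-1}|h|_j^2\le CN^{1-\beta}\|h\|^2_{\mathcal H}$.*

*Proof.* By the spectral representation, $\|h\|_{\mathcal H}$ is a constant multiple of the homogeneous Sobolev norm of order $H+\frac12$.

For $H<1/2$, its square is a multiple of $\iint|h_t-h_s|^2|t-s|^{-2-2H}ds\,dt$. By the Besov–variation embedding [FV2], the part of this integral over $[j,j+1]^2$ controls the squared $(H+\frac12)^{-1}$-variation on $[j,j+1]$. Sum over $j$.

For $H\ge1/2$, the Sobolev embedding gives $\|h'\|_{L^{1/(1-H)}}\le C\|h\|_{\mathcal H}$. By Hölder's inequality,

$$\sum_{j<N}|h|_j^2\le\int_0^N|h'|^2\le N^{2H-1}\|h'\|_{L^{1/(1-H)}}^2 .$$

In both cases $h$ is continuous and has finite variation of an order less than $q$, so its blocks lie in $\mathcal V$. ∎

### 4.2 Controls with a prescribed endpoint

The bumps cannot change the increment of the noise over a block. We therefore need to steer the solution while the endpoint of the control is prescribed.

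**Lemma 7.** *There is a closed ball $\mathfrak B$ such that, for every $\bar M$ and all sufficiently large $T$, the following holds. If $|x|\le\bar M$ and $|a|\le T/(2m)$, there is a continuous family of controls $(u_\theta)_{\theta\in\mathfrak B}$ with $\Phi(x,u_\theta)=\theta$ and $u_\theta(T)=a$.*

*Proof.* Let $e_1,\dots,e_m$ be the standard basis of $\mathbb R^m$. The vector field $b\pm\sigma e_i$ points inward on large spheres, so it has a zero $z_i^\pm$. The control with derivative $\pm e_i$ holds the solution at $z_i^\pm$.

Using (C), travel from $x$ through these $2m$ points in a fixed order, and then to $\theta$. Choose $\mathfrak B$ so small that the last leg can be chosen continuously in $\theta$. The travel takes time $(2m+1)T_0$. By compactness, the legs can be chosen so that their total control increment $a'(x,\theta)$ is bounded by a constant depending only on $\bar M$.

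Put $T'=T-(2m+1)T_0$, and pause at $z_i^\pm$ for the time

$$\frac{T'}{2m}\pm\frac{a_i-a_i'(x,\theta)}2 .$$

For large $T$ these times are non-negative. They sum to $T'$, and the pauses contribute $a-a'$ to the increment of the control. Continuity in $\theta$ follows from continuity of translation in $L^1$. ∎

### 4.3 Constants and minorisation

For a given $T$, choose $(\varphi_j)\subset C_c^\infty(0,T)$ dense in $\mathcal V_0=\{h\in\mathcal V:h_T=0\}$. Write $B=R+Z$ by Lemma 1, with the $\varepsilon_j$ so small that $\mathbb E|Z|_i^\mu\le1$ for all $i$.

Let $R^{(k)}$ and $Z^{(k)}$ be the increments on $[kT,(k+1)T]$. The $R^{(k)}$ are identically distributed, since their covariance is that of $B$ minus that of $Z^{(0)}$. Given $\mathcal G$, the sequence $(X_{kT})$ is a Markov chain with kernels $P_{R^{(k)}}$, where

$$P_w(x,\cdot)=\mathcal L\big(\Phi(x,w\oplus Z^{(0)})\big).$$

Put

$$v_i(w)=\sum_{0\le j<i}\gamma^{i-1-j}(1+\|w\|_j)^\mu,\qquad \tilde v_i(h)=\sum_{0\le j<i}\gamma^{i-1-j}|h|_j^\mu.$$

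By fact 1 and Lemma 5, there is $C_0\ge1$, *independent of $T$*, such that

$$\mathbb Ev_i(R)\le C_0,\qquad v_i(w+h)\le C_0\big(v_i(w)+\tilde v_i(h)\big), \tag{4.1}$$

$$\mathbb E\big[|X_{k'T}|\,\big|\,\mathcal G,X_{kT}\big]\le\gamma|X_{kT}|+C_0\,v_{k'T}(R)\qquad(k<k'). \tag{4.2}$$

Set $M=C_0^2(16C_0+1)$ and $\bar M=4M/(1-\gamma)$. Now fix $T$ so large that Lemma 7 applies and $\mathbb P(|B_T|\le T/(2m))>15/16$. This is possible because $H<1$.

Consider the Borel set

$$\mathcal S=\{w\in\mathcal W:\ |w_T|\le T/(2m),\ \ 0\in\overline{w\oplus\mathcal V}\}.$$

Let $O$ be an open neighbourhood of $0$. By fact 2, the event $\{B|_{[0,T]}\in O\oplus\mathcal V\}$ has positive probability. It is invariant under Cameron–Martin shifts, so it has probability one by the Gaussian zero–one law [Bo, §2.5].

Since $R^{(0)}$ differs from $B|_{[0,T]}$ by an element of $\mathcal V_0$, it follows that $\mathbb P(R^{(0)}\in\mathcal S)>15/16$. Choose a compact set $\mathcal K\subset\mathcal S$ with $\mathbb P(R^{(0)}\in\mathcal K)\ge15/16$.

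**Lemma 8.** *There are $p_0,\eta>0$ such that $\|P_{w\oplus h}(x,\cdot)-P_{w\oplus h}(x',\cdot)\|_{TV}\le1-p_0$ whenever $w\in\mathcal K$, $\|h\|_{\mathcal V}\le\eta$ and $|x|,|x'|\le\bar M$.*

*Proof.* Let $4r$ be the radius of $\mathfrak B$, and let $U$ be the concentric ball of radius $r$. Fix $w\in\mathcal K$ and $|x|\le\bar M$. Take $u_\theta$ from Lemma 7 with $a=w_T$.

There are $g_i\in\mathcal V$ with $w\oplus g_i\to0$. After adding linear paths that tend to $0$, we may assume $g_i(T)=-w_T$. Then $g_i+u_\theta\in\mathcal V_0$, and $\Phi(x,w\oplus(g_i+u_\theta))\to\Phi(x,u_\theta)$ uniformly on $\mathfrak B$.

Fix a large $i$ and approximate $\theta\mapsto g_i+u_\theta$ using a partition of unity. This gives a finite sum $h_\theta=\sum_ja_j(\theta)\varphi_j$, with Lipschitz coefficients, such that

$$|\Phi(x,w\oplus h_\theta)-\theta|\le2r\qquad(\theta\in\mathfrak B).$$

By Lemma 5 and compactness of $\mathfrak B$, there are $\eta_0,\Lambda>0$ and a neighbourhood $\mathcal N$ of $(x,w)$ with the following property. For $(\tilde x,\tilde w)\in\mathcal N$ and $\|z\|_{\mathcal V}\le\eta_0$, the map $F(\theta)=\Phi(\tilde x,\tilde w\oplus(z+h_\theta))$ is $\Lambda$-Lipschitz and satisfies $|F(\theta)-\theta|\le3r$. Lemma 2 and Fubini's theorem give

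$$\int_{\mathfrak B}\mathbb P\big(\Phi(\tilde x,\tilde w\oplus(Z^{(0)}+h_\theta))\in A\big)\,d\theta\ \ge\ \mathbb P(\|Z^{(0)}\|_{\mathcal V}\le\eta_0)\,\Lambda^{-n}\,\mathrm{Leb}(A\cap U).$$

The probability on the right is positive, because $Z^{(0)}$ is a centred Gaussian element of the separable space $\mathcal V$. The $h_\theta$ are bounded in the Cameron–Martin space of $Z^{(0)}$. So (2.2) gives

$$P_{\tilde w}(\tilde x,A)\ge c\,\mathrm{Leb}(A\cap U)^2\quad\text{on }\mathcal N.$$

By compactness, this holds with a single $c$ on a neighbourhood of $\{|x|\le\bar M\}\times\mathcal K$. For small $\eta$, that neighbourhood contains all the pairs $(x,w\oplus h)$ in the statement.

Finally, one of $A$ and $A^c$ contains half the volume of $U$. With $P=P_{w\oplus h}$,

$$P(x,A)-P(x',A)=1-P(x,A^c)-P(x',A)\le1-c\,\mathrm{Leb}(U)^2/4.\qquad∎$$

### 4.4 Counting good blocks

Call $k$ *good* if $C_0v_{kT}(R)\le M$ and $R^{(k)}=w\oplus h$ for some $w\in\mathcal K$ and $\|h\|_{\mathcal V}\le\eta$. We claim that

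$$\mathbb P(\text{fewer than }N/2\text{ of the indices }0\le k<N\text{ are good})\le e^{-cN^\beta}. \tag{4.3}$$

As in [CLL], we combine Gaussian isoperimetry with translation of rough paths.

Let $\Gamma$ be the Borel set of liftable paths $w$ on $[0,NT]$ for which at least $3N/4$ indices $k<N$ satisfy both $w^{(k)}\in\mathcal K$ and $v_{kT}(w)\le16C_0$. For $R$, each index fails with probability at most $1/8$. Markov's inequality gives $\mathbb P(R\in\Gamma)\ge1/2$.

The covariance of $R$ is dominated by that of $B$, so the Cameron–Martin unit ball of $R$ is contained in that of $B$. By Borell's inequality [Bo, §4.3], with probability at least $1-e^{-s^2/2}$ we can write $R=w+h$ on $[0,NT]$ with $w\in\Gamma$ and $\|h\|_{\mathcal H}\le s$.

Since $2/\mu\le1$, we have $\tilde v_i(h)^{2/\mu}\le\sum_{j<i}\gamma^{2(i-1-j)/\mu}|h|_j^2$. Also $\|h^{(k)}\|^2_{\mathcal V}\le T\sum_{kT\le j<(k+1)T}|h|_j^2$. By Lemma 6,

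$$\#\{k<N:\ \tilde v_{kT}(h)>1\ \text{ or }\ \|h^{(k)}\|_{\mathcal V}>\eta\}\le C\sum_{j<NT}|h|_j^2\le CN^{1-\beta}s^2.$$

This is at most $N/4$ if $s^2=cN^\beta$ with $c$ small. At least $N/2$ indices remain, and they are good by (4.1). This proves (4.3).

Now condition on $\mathcal G$, and let $k_1<k_2<\cdots$ be the good indices. By (4.2) and Lemma 8, the kernels from time $k_iT$ to time $k_{i+1}T$ satisfy the hypotheses of Lemma 3. Also $\mathbb E[|X_{k_1T}|\mid\mathcal G]\le|X_0|+M$.

Outside the event in (4.3), the conditional laws at time $NT$ are therefore within $Ce^{-cN}(1+|X_0|+|X_0'|)$. As in §3, the same bound holds for the future paths. Taking expectations gives

$$\|\mathcal L(X_{NT+\cdot})-\mathcal L(X'_{NT+\cdot})\|_{TV}\le e^{-cN^\beta}+Ce^{-cN}(1+\mathbb E|X_0|+\mathbb E|X'_0|).$$

The distance between the laws of the future paths is non-increasing in time. Lemma 4 completes the proof under (C).

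### 4.5 Hypoelliptic equations

We use a classical fact of control theory (see [Co]). If the parabolic Hörmander condition holds at $x$, then on every time interval there is a *regular* control from $x$, meaning one at which the endpoint map has surjective differential.

**Proof under (C′).** For $H>1/2$, (2.1) gives $\|h\|_{\mathcal H}\le C\|h'\|_{W^{1,2}}$. So Lemma 1 holds, with the same proof, for functions $\varphi_j$ that vanish on $(-\infty,0]$ and have $\varphi_j'\in C_c^\infty(0,T)$. These can be chosen dense in $\mathcal V$. We may therefore replace $\mathcal V_0$ by $\mathcal V$ and drop every constraint on $w_T$ and $u_\theta(T)$.

Fix an integer $T>t_0$. A regular control and the inverse function theorem give a ball $\mathfrak B$, of radius $4r$ say, and a continuous family of controls steering $x_*$ to $\theta\in\mathfrak B$ in time $T-t_0$. Precede these by one control that takes $x$ sufficiently close to $x_*$. The resulting family satisfies $|\Phi(x,u_\theta)-\theta|\le r$, which is all the proof of Lemma 8 needs. The rest is unchanged. ∎

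**A criterion for (C).** In setting (I), suppose that $b$ is smooth, that Hörmander's condition holds everywhere, and that the set reachable at time $t_0$ from any point is dense.

A regular control for the time-reversed system shows that an open set of points can be steered exactly to $y$ in unit time. Start from $x$ with a regular control for unit time, steer into that open set, and then steer to $y$. The concatenated control is regular, because flows are diffeomorphisms. The implicit function theorem gives (C) with $T_0=t_0+2$.

## 5. Proof of Theorem 3

Let $b(x)=-x\,a(x)$, where $a:\mathbb R\to[1/8,2]$ is smooth and satisfies

* $a=2$ on $(-\infty,2]\cup[7,8]$;
* $a=1/8$ on $[3,4]$;
* $a(8x)=a(x)$ for $x\ge1$.

Then (L) holds and all derivatives of $b$ are bounded. Put $K=\|b'\|_\infty$. For $v=8^k$ with $k\ge0$,

$$b+v\le-v\ \text{ on }[v,2v],\qquad b+v\ge v/2\ \text{ on }[3v,4v]. \tag{5.1}$$

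Let $x<y$ and let $t$ be large. Choose a power $v$ of $8$, of order $\sqrt{\log t}$, such that

$$\Omega_t=\{|B_s-B_r|\le v/4\ \text{ for all }r,s\in[0,t]\text{ with }|s-r|\le1\}$$

has probability at least $1/2$. This is possible by Gaussian tail bounds and a union bound.

Let $X^x(\theta)$ be the solution with noise $B+h_\theta$, where $h_\theta'=\theta\mathbf 1_{[0,1]}+v\mathbf 1_{[1,t]}$. At time $1$ we have $\partial_\theta X^x_1\in[e^{-K},e^K]$ and $\partial_xX^x_1\ge e^{-K}$. One-dimensional flows preserve order. So $X_t^x(\theta)$ is continuous and strictly increasing in $\theta$, and

$$X_t^y(\theta)\ge X_t^x(\theta+c_0),\qquad c_0=e^{-2K}(y-x). \tag{5.2}$$

On $\Omega_t$ we have $|B_s-B_r|\le\frac v4(1+|s-r|)$. By (5.1), during $[1,t]$ the solution cannot cross $[v,2v]$ upwards, and it cannot cross $[3v,4v]$ downwards.

Also $|X_1^x(0)|\le Cv$ on $\Omega_t$. So for a suitable constant $C_1$ we have $X_1^x(-C_1v)\le v$ and $X_1^x(C_1v)\ge4v$. Consequently

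$$X_t^x(-C_1v)<2v,\qquad X_t^x(C_1v)>3v.$$

Thus $X_t^x(\theta_*)=5v/2$ for some random $\theta_*$ with $|\theta_*|\le C_1v$. By (5.2), every $\theta\in(\theta_*-c_0,\theta_*)$ satisfies

$$X_t^x(\theta)<5v/2<X_t^y(\theta).$$

By Fubini's theorem, there is a deterministic $\theta$ with $|\theta|\le C_1v+c_0$ for which this event has probability at least $c/v$.

By (2.1) and scaling, $\|h_\theta\|_{\mathcal H}^2\le Cv^2t^{2-2H}$. Since $X_t^x\le X_t^y$, (2.2) gives

$$\mathbb P(X^x_t\le\tfrac{5v}2)-\mathbb P(X^y_t\le\tfrac{5v}2)=\mathbb P(X_t^x\le\tfrac{5v}2<X_t^y)\ge cv^{-2}e^{-Cv^2t^{2-2H}}.$$

As $v^2\le C\log t$, the theorem follows. ∎

## 6. Proof of Theorem 4

There is now no Gaussian part to split. We use the generalised coupling method of [HMS, BKS]. The control is a tempered fractional derivative of the discrepancy between two solutions, and it is implemented by adding ever smaller jumps to $L$.

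### Step 1: a Markov state

On $(0,\infty)$ write $g=g_\infty+g_0$, where $g_\infty=\lambda^{-d}$. Put $\eta=\lambda/2$. Let $\mathbb M$ be the Hilbert space of functions on $(0,\infty)$ with norm

$$\|m\|^2=\int_0^\infty e^{2\eta s}\big(|m(s)|^2+\mathbf 1_{s\ge1}|m'(s)|^2\big)\,ds.$$

Then $\|g_0\|<\infty$ and $\|m(t+\cdot)\|\le e^{-\eta t}\|m\|$. For an initial state $(Y_0,m_0)\in\mathbb R^n\times\mathbb M$, define

$$m_t=m_0(t+\cdot)+\int_0^tg_0(t-s+\cdot)\,dL_s,\qquad Y_t=Y_0+\int_0^tb(X_s)\,ds+g_\infty L_t,$$

$$X_t=Y_t+m_0(t)+\int_0^tg_0(t-s)\,dL_s.$$

Then $S_t=(Y_t,m_t)$ is a Markov process. Call its semigroup $P_t$.

We recover (1.1) by taking $m_0(s)=\int_{-\infty}^0g_0(s-r)\,dL_r$ and $Y_0=X_0-\int_{-\infty}^0g_0(-r)\,dL_r$. This initial state is independent of $(L_t)_{t\ge0}$, and $\mathbb E\|S_0\|\le C(1+\mathbb E|X_0|)$.

For a deterministic initial state, we claim that

$$\mathbb E\|S_t\|\le Ce^{-ct}\|S_0\|+C. \tag{6.1}$$

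For $m_t$ this follows from the Itô isometry. For $Y_t$, let $dO=-O\,dt+g_\infty dL$ with $O_0=0$, and put $y=Y-O$. By (L) and the Lipschitz bound,

$$\tfrac d{dt}|y|\le C-\kappa|y|+C\Big(|O_t|+|m_0(t)|+\Big|\int_0^tg_0(t-s)\,dL_s\Big|\Big).$$

The two random terms in the bracket have bounded means, and (6.1) follows.

### Step 2: the control

Take two initial states at distance $r>0$. We drive $S$ from the first by $L$, and $\tilde S$ from the second by $\tilde L=L+A$, where $A$ is constructed below. Write $\Delta$ for differences between the two systems, and put $\rho=\tilde X-X$, extended by zero to $t<0$.

Let $K$ be the Lipschitz constant of $b$. Put $\Lambda=\eta+4K$ and $e_\Lambda(t)=e^{-\Lambda t}\mathbf 1_{t\ge0}$. Choose a probability density $\chi\in C_c^\infty(\delta,2\delta)$, with $\delta$ so small that $\Lambda(e_\Lambda-e_\Lambda*\chi)$ has norm at most $1/4$ in $L^1(e^{\eta t}dt)$.

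Let $\chi_d$ have Laplace transform $(\lambda+z)^d\hat\chi(z)$. For an integer $k>d$, it is the convolution of $(\lambda+\partial_t)^k\chi$ with $t_+^{k-d-1}e^{-\lambda t}/\Gamma(k-d)$. So it is smooth, vanishes on $(-\infty,\delta]$, and lies in $L^1(e^{\eta t}dt)$. Define

$$u=-\Lambda\,\chi_d*\rho,\qquad\varepsilon_t=(r\wedge1)\,e^{-2\eta t/(2-\alpha)}.$$

The Laplace transform of $g$ is $z^{-1}(\lambda+z)^{-d}$. Hence

$$(g*u)(t)=-\Lambda\int_0^t(\chi*\rho)(s)\,ds. \tag{6.2}$$

By thinning an independent Poisson measure, let $A^i$ be a sum of extra jumps with intensity $\psi^i_t(z)\,\nu(dz)\,dt$, where

$$\psi_t^i(z)=\frac{(u^i_tz)_+\,\mathbf 1_{|z|\le\varepsilon_t}}{s_{\operatorname{sign}z}(\varepsilon_t)}.$$

By construction and (1.2),

$$\int z\psi_t^i\,d\nu=u_t^i,\qquad\int|z|\psi_t^i\,d\nu=|u_t^i|,\qquad\int z^2\psi_t^i\,d\nu\le\varepsilon_t|u^i_t|,\qquad\int(\psi^i_t)^2d\nu\le C|u_t|^2\varepsilon_t^{\alpha-2}. \tag{6.3}$$

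The value $u_t$ depends only on $\rho$ before time $t-\delta$. So all the processes are defined by induction over intervals of length $\delta$, and $\rho$ and $u$ are square integrable on $\Omega\times[0,\tau]$ for every $\tau$.

By (6.3), $A_t=\int_0^tu\,ds+\mathcal M_t$, where $\mathcal M$ is a martingale with $d\langle\mathcal M\rangle_t\le C\varepsilon_t|u_t|\,dt$.

### Step 3: decay

Put $f=\Delta Y_0+\Delta m_0+g*d\mathcal M$. By (6.2), $\rho_t=f_t+\int_0^t(\Delta b-\Lambda\chi*\rho)\,ds$. Variation of constants gives

$$\rho=(f-\Lambda e_\Lambda*f)+e_\Lambda*\Delta b+\Lambda(e_\Lambda-e_\Lambda*\chi)*\rho.$$

Write $[\![\rho]\!]^2=\mathbb E\int_0^\tau e^{2\eta t}|\rho_t|^2dt$. By Young's inequality, each of the last two terms has norm at most $[\![\rho]\!]/4$. Also $[\![u]\!]\le C[\![\rho]\!]$. The first term equals

$$e_\Lambda\Delta Y_0+(\Delta m_0-\Lambda e_\Lambda*\Delta m_0)+\tilde g*d\mathcal M,\qquad\tilde g=g_\infty e_\Lambda+g_0-\Lambda e_\Lambda*g_0\in L^2(e^{2\eta t}dt).$$

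Since $\alpha>0$, we have $[\![\varepsilon]\!]\le Cr$. The Itô isometry and Cauchy–Schwarz give

$$[\![\rho]\!]^2\le Cr^2+C\,\mathbb E\int_0^\tau e^{2\eta t}\varepsilon_t|u_t|\,dt\le Cr^2+Cr[\![\rho]\!].$$

Hence, uniformly in $\tau$,

$$[\![\rho]\!]+[\![u]\!]\le Cr. \tag{6.4}$$

We have $\Delta m_t=\Delta m_0(t+\cdot)+\int_0^tg_0(t-s+\cdot)\,dA_s$. So (6.4) gives $\mathbb E\|\Delta m_t\|^2\le Cr^2(1+t)e^{-2\eta t}$.

Next, $\Delta Y=\rho-\Delta m_0-g_0*dA$ gives $[\![\Delta Y]\!]\le Cr$. Average the identity

$$\Delta Y_t=\Delta Y_s+\int_s^t\Delta b+g_\infty(A_t-A_s)$$

over $s\in[t-1,t]$. This gives $\mathbb E|\Delta Y_t|^2\le Cr^2e^{-2\eta t}$. Altogether,

$$\mathbb E\|\tilde S_t-S_t\|^2\le Cr^2e^{-\eta t},\qquad t\ge1. \tag{6.5}$$

### Step 4: the cost of the control

Suppose the intensity of a Poisson measure is multiplied by a predictable factor $1+\psi$. The variational formula of [BDM, Theorem 2.1] implies that the relative entropy of the new law with respect to the old one is at most $\mathbb E\iint\big((1+\psi)\log(1+\psi)-\psi\big)\,d\nu\,dt$.

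For $\psi\ge0$ the integrand is at most $\psi^2/2$. By (6.3) and (6.4), on every finite horizon,

$$\mathrm{KL}\big(\mathcal L(\tilde L)\,\big|\,\mathcal L(L)\big)\le C(r\wedge1)^{\alpha-2}[\![u]\!]^2\le C\max(r^\alpha,r^2).$$

Put $\Theta=\|\mathcal L(\tilde S_t)-P_t(\tilde S_0,\cdot)\|_{TV}$. The Pinsker and Bretagnolle–Huber inequalities give, uniformly in $t$ and with some $C_1\ge1$,

$$\Theta\le C_1r^{\alpha/2}\ \text{ if }r\le1,\qquad\Theta\le1-\tfrac12e^{-C(1+r^2)}\ \text{ for all }r. \tag{6.6}$$

### Step 5: conclusion

Let $\mathfrak d(S,S')=1\wedge4C_1\|S-S'\|^{\alpha/2}$, and let $W_{\mathfrak d}$ be the associated transport distance. Gluing couplings and using (6.5) gives

$$W_{\mathfrak d}\big(P_t(S_0,\cdot),P_t(\tilde S_0,\cdot)\big)\le Cr^{\alpha/2}e^{-ct}+\Theta.$$

Fix any bounded set of states. By (6.6), the following hold for all large $t$.

* The left side is at most $\frac12\mathfrak d(S_0,\tilde S_0)$ whenever $\mathfrak d(S_0,\tilde S_0)<1$.
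* The left side is bounded away from $1$ when both states lie in the bounded set.

Together with the Lyapunov bound (6.1), these are the hypotheses of the weak Harris theorem [HMS, Theorem 4.8]. It states that some $P_{t_*}$ halves the transport cost associated with $\big(\mathfrak d(S,S')(1+\|S\|+\|S'\|)\big)^{1/2}$. Iterating,

$$W_{\mathfrak d}\big(\mathcal L(S_t),\mathcal L(S_t')\big)\le Ce^{-ct}(1+\mathbb E\|S_0\|+\mathbb E\|S'_0\|).$$

Couple $S_{t-1}$ and $S'_{t-1}$ accordingly, and use the same increments of $L$ afterwards. Evaluation at points $s\ge1$ is a bounded functional on $\mathbb M$. So Gronwall's lemma gives

$$|X_{t+s_i}-X'_{t+s_i}|\le C_{s_i}\|S_{t-1}-S'_{t-1}\|.$$

This is the required estimate between any two solutions. The same bound, with (6.1), gives $\sup_t\mathbb E|X_t^0|<\infty$. Lemma 4 completes the proof. ∎
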